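\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter{\inner}{\langle}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\nn}{\bm{n}}
\newcommand{\mm}{\bm{m}}
\newcommand{\ee}{\bm{e}}
\newcommand{\vv}{\bm{v}}
\newcommand{\bnu}{\bm{\nu}}
\newcommand{\bom}{\bm{\omega}}
\newcommand{\kF}{\bm{k}^F}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dA}{\,\mathrm{d}A}

\title[Capillary hypersurfaces with arbitrary contact angles]{Capillary hypersurfaces in a wedge with arbitrary contact angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

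\begin{abstract}
We prove that a compact embedded capillary hypersurface of constant mean curvature in a Euclidean wedge is spherical, for all contact angles in $(0,\pi)$, in every dimension and without any topological assumption. This answers a question of McCuan. The theorem also holds for positive constant higher order mean curvatures, and for every anisotropy with one mirror symmetry in a direction of the edge. Its proof rests on directional Minkowski formulae. For anisotropies without symmetry we prove a Heintze-Karcher type inequality with wetting terms. It shows that an embedded drop of constant anisotropic mean curvature can span the wedge only if a Wulff shape can.
\end{abstract}

\maketitle

\section{Introduction}

In the absence of gravity, the free surface of a liquid drop at rest has constant mean curvature and meets each wall of its container at a constant angle \cite{Finn}. If the surface tension depends on direction, mean curvature is replaced by its anisotropic counterpart, and spheres by Wulff shapes. In a wedge, a drop may cover part of the edge, sit on one face, or form a bridge between the two faces. This paper is mainly about the last possibility.

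Alexandrov \cite{Alex} proved by moving planes that a closed embedded hypersurface of constant mean curvature is a sphere. Montiel and Ros \cite{MR} obtained this theorem, and its version for higher order mean curvatures, from the Minkowski formulae and the Heintze-Karcher inequality. Wente \cite{Wente} adapted moving planes to drops in a half-space. The anisotropic theorems are due to He, Li, Ma and Ge \cite{HLMG} in the closed case and to Jia, Wang, Xia and Zhang \cite{JWXZ2} in a half-space.

Consider now a wedge of opening angle $\alpha$, with contact angles $\theta_1,\theta_2$. A hypersurface that meets both faces but not the edge is called a \emph{spanner}. McCuan \cite{McCuan} showed that spherical spanners in $\R^3$ exist exactly when $\theta_1+\theta_2>\pi+\alpha$, and that otherwise there is no embedded annular spanner of constant mean curvature. He asked whether non-spherical embedded spanners exist when $\theta_1+\theta_2>\pi+\alpha$. He also raised the problem of extending the non-existence theorem to higher topology, and reported such an extension for $\theta_1,\theta_2\le\pi/2$. Park \cite{Park} proved that embedded annular spanners are spherical. Embeddedness is needed, by an example of Wente \cite{Wente2}. Jia, Wang, Xia and Zhang \cite{JWXZ} treated arbitrary topology and dimension under the condition
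\begin{equation}\label{eq:CF}
|\pi-\theta_1-\theta_2|\le\alpha\le\pi-|\theta_1-\theta_2|,
\end{equation}
and Ma, Ma and Yang \cite{MMY} extended their theorem to the anisotropic setting. Condition \eqref{eq:CF} excludes every pair of angles for which a spherical spanner exists. Our aim is to remove it.

We use the setting of \cite{MMY}. Let $n\ge2$, let $\nn_1,\nn_2\in\R^{n+1}$ be linearly independent unit vectors, and put
\[
\W=\{x\in\R^{n+1}\mid \inner{x,\nn_i}<0,\ i=1,2\}.
\]
The open faces of $\W$ are denoted by $P_1,P_2$ and its edge by $L$. Let $F$ be the support function of a convex body $K$ whose boundary $\mathcal W$, the \emph{Wulff shape}, is smooth and positively curved. Let $\Phi\colon\mathbb S^n\to\mathcal W$ be the inverse of the Gauss map.

Throughout, $\Sigma$ is a smooth, compact, connected, embedded hypersurface with interior $\mathring\Sigma\subset\W$ and boundary in $\partial\W$. If it meets $L$, it does so transversally and has a corner there. Together with $\partial\W$ it encloses a bounded domain $\Omega$. We write $\bnu$ for the outward unit normal, $\bnu^F=\Phi(\bnu)$ for the anisotropic normal, and $H_r^F$ for the normalized $r$-th anisotropic mean curvature, with $H_0^F=1$ and $H_{n+1}^F=0$. Fix constants
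\begin{equation}\label{eq:range}
\omega_i\in(-F(-\nn_i),F(\nn_i)),\qquad i=1,2,
\end{equation}
and let $\bom=(\omega_1,\omega_2)$. We call $\Sigma$ \emph{$\bom$-capillary} if
\[
\inner{\bnu^F,\nn_i}=\omega_i\quad\text{on }\partial_i\Sigma:=\Sigma\cap\overline{P_i},\qquad i=1,2.
\]
Condition \eqref{eq:range} only says that $\Sigma$ is transversal to the faces. If $F\equiv1$, then $\omega_i=-\cos\theta_i$ with $\theta_i\in(0,\pi)$.

Let $\kF$ be any vector with $\inner{\kF,\nn_i}=\omega_i$ for $i=1,2$. The main result of \cite{MMY} assumes that $\kF$ can be chosen in $K$, which is the anisotropic form of \eqref{eq:CF}. Otherwise the weight $F(\bnu)-\inner{\kF,\bnu}$ in the Heintze-Karcher inequality of \cite{JWXZ,MMY} can be negative. Our first result trades this weight for two others, which involve only one direction along the edge.

\begin{theorem}\label{thm:mink}
Let $\Sigma$ be $\bom$-capillary and disjoint from $L$. For a unit vector $\ee\in L$ put
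\[
p=\inner{x,\ee}\inner{\bnu,\ee},\qquad q=\inner{\bnu^F,\ee}\inner{\bnu,\ee}.
\]
Then, for $j=1,\dots,n+1$,
\begin{equation}\label{eq:mink}
\int_\Sigma H^F_{j-1}\bigl(F(\bnu)-\inner{\kF,\bnu}\bigr)\dA
=\int_\Sigma\bigl((n+1-j)H^F_j\,p+jH^F_{j-1}\,q\bigr)\dA .
\end{equation}
\end{theorem}

Moving planes can be applied in a wedge only along the edge, and the symmetry they give does not by itself determine $\Sigma$. It does, however, make $p$ and $q$ nonnegative. Combined with \eqref{eq:mink}, this gives our main theorem.

\begin{theorem}\label{thm:main}
Suppose that $K$ is symmetric in a hyperplane orthogonal to some unit vector $\ee\in L$. Let $\bom$ be arbitrary in \eqref{eq:range}, and let $r\in\{1,\dots,n\}$. If $\Sigma$ is $\bom$-capillary and $H_r^F$ is a positive constant, then $\Sigma$ is a truncated Wulff shape.
\end{theorem}

\begin{remark}\label{rem:main}
(i) Positivity of the constant is automatic if $r=1$. It is also automatic if some $b\in K$ satisfies $\inner{b,\nn_i}<\omega_i$ for $i=1,2$; for $F\equiv1$ this means $\theta_1+\theta_2>\pi-\alpha$. See Lemmas \ref{lem:reduce} and \ref{lem:positive}.

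(ii) The map $\bnu^F$, the curvatures $H_r^F$ and the class of capillary hypersurfaces are preserved when one linear isomorphism is applied to $\Sigma$, $K$ and $\W$. So it is enough that $K$ be invariant under an oblique reflection in the direction $\ee$. Every ellipsoid has this property.
\end{remark}

For anisotropies without symmetry we use a different argument. Let $\Gamma_i$ be the \emph{wetted region}, that is, the interior of $\overline\Omega\cap P_i$ in $P_i$. Let $\mm_i$ be its outward unit conormal, and put
\[
\mathcal L_i=\int_{\partial\Gamma_i}\inner{\bnu^F,\mm_i}\,\dd s .
\]
We say that $\bom$ is in the \emph{bridge range} if the set
\[
K^+=\{b\in K\mid\inner{b,\nn_i}\ge\omega_i,\ i=1,2\}
\]
is empty. By Lemma \ref{lem:bridge}, this happens exactly when some truncated Wulff shape is an $\bom$-capillary spanner.

\begin{theorem}\label{thm:HK}
Let $F>0$, and let $\Sigma$ be $\bom$-capillary and disjoint from $L$, with $H_1^F>0$. Assume one of the following:
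\begin{enumerate}
\item[(a)] $\omega_1\le0$ and $\omega_2\le0$;
\item[(b)] $\bom$ is in the bridge range, $\omega_1=0$, and $\Gamma_2$ is nonempty and convex.
\end{enumerate}
Then
\begin{equation}\label{eq:HK}
\int_\Sigma\frac{F(\bnu)}{H_1^F}\dA+n\sum_{i:\,\Gamma_i\ne\varnothing}\omega_i\frac{|\Gamma_i|^2}{\mathcal L_i}\ \ge\ (n+1)|\Omega|,
\end{equation}
with equality if and only if $\Sigma$ is a truncated Wulff shape.
\end{theorem}

For $F\equiv1$ and a single face, case (a) is an inequality of Jia, Xia and Zhang \cite{JXZ}, who derived it from Reilly's formula and a mixed boundary value problem. Our proof instead follows the normal segments until they reach the faces. The normalizations in (a) and (b) can be arranged by translating $K$, and we obtain the following.

\begin{theorem}\label{thm:general}
Let $K$ be arbitrary and let $\Sigma$ be $\bom$-capillary. Then $\Sigma$ is a truncated Wulff shape in each of the following cases:
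\begin{enumerate}
\item[(i)] $\bom$ is not in the bridge range and $H_1^F$ is constant;
\item[(ii)] $\bom$ is in the bridge range, $H_r^F$ is constant for some $r\in\{1,\dots,n\}$, and at least one wetted region is convex.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
(i) For every $K$, an embedded $\bom$-capillary spanner of constant anisotropic mean curvature exists if and only if $\bom$ is in the bridge range.

(ii) Let $F\equiv1$ and $\theta_1,\theta_2\in(0,\pi)$. Every capillary hypersurface $\Sigma$ of constant mean curvature in $\overline\W$ is part of a sphere. A spanner of this kind exists if and only if $\theta_1+\theta_2>\pi+\alpha$.
\end{corollary}

Part (ii) settles both of McCuan's problems for transversal contact.

\begin{remark}
We do not know whether the symmetry of $K$ can be dropped from Theorem \ref{thm:main} altogether. For $r=1$, the only case left open is that of a spanner in the bridge range with two non-convex wetted regions. For $r\ge2$ and $K$ without symmetry, we add nothing to \cite{MMY} outside the bridge range. We also do not treat constants $H_r^F\le0$, $r\ge2$, when Remark \ref{rem:main}(i) fails to exclude them.
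\end{remark}

Section \ref{sec:pre} collects the facts about Wulff shapes and capillary boundaries that we need. Theorem \ref{thm:mink} is proved in Section \ref{sec:mink} and Theorem \ref{thm:HK} in Section \ref{sec:HK}. Section \ref{sec:alex} discusses ellipticity, carries out the reflection, and proves the rigidity statements. The proof of Theorem \ref{thm:main} does not use Section \ref{sec:HK}.

\section{Preliminaries}\label{sec:pre}

\subsection{Wulff shapes}
Extend $F$ one-homogeneously to $\R^{n+1}$. Then $\Phi=DF$, and $A^F=\dd\Phi$ is symmetric and positive definite on each tangent space of $\mathbb S^n$. Moreover
\begin{equation}\label{eq:support}
\inner{b,\xi}\le\inner{\Phi(\xi),\xi}=F(\xi)\qquad\text{for }b\in K,\ \xi\in\mathbb S^n .
\end{equation}
Replacing $K$ by $K-b$ replaces $\bnu^F$ by $\bnu^F-b$ and $\omega_i$ by $\omega_i-\inner{b,\nn_i}$. This changes neither the curvatures nor the property of being in the bridge range. The new support function is positive when $b\in\mathring K$.

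We call $\Sigma$ a \emph{truncated Wulff shape} if $x=y+\rho\,\bnu^F(x)$ on $\Sigma$ for some point $y$ and some $\rho>0$, so that $\Sigma\subset y+\rho\mathcal W$. By \eqref{eq:range}, each slice
\[
K_i=\{b\in K\mid\inner{b,\nn_i}=\omega_i\}
\]
contains interior points of $K$.

\begin{lemma}\label{lem:bridge}
The following are equivalent.
\begin{enumerate}
\item $\bom$ is in the bridge range.
\item $\inner{b,\nn_2}<\omega_2$ on $K_1$ and $\inner{b,\nn_1}<\omega_1$ on $K_2$.
\item Some truncated Wulff shape is an $\bom$-capillary spanner.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2). If (2) holds, then $K^+$ is a proper subset of $K$ that is both open and closed in $K$, so it is empty. In that case $(\mathcal W-\kF)\cap\overline\W$ is a Wulff shape with two caps removed whose closures are disjoint. This is a spanner as in (3).

Suppose that $\Sigma$ is as in (3). Then $\inner{y,\nn_i}=-\rho\,\omega_i$ for $i=1,2$. The closed $(n-1)$-manifold $\bnu^F(\partial_1\Sigma)$ lies in the connected $(n-1)$-manifold $\partial K_1$, hence equals it. Since $\inner{x,\nn_2}<0$ on $\partial_1\Sigma$, we get $\inner{b,\nn_2}<\omega_2$ on $\partial K_1$, and so on $K_1$. The same argument applies to $K_2$.
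\end{proof}

\subsection{The anisotropic shape operator}
The operator $\dd\bnu^F=A^F\circ\dd\bnu$ on $T\Sigma$ is self-adjoint for the inner product $\inner{(A^F)^{-1}\cdot,\cdot}$. Its eigenvalues are the anisotropic principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$, and $H_r^F=\sigma_r(\kappa)/\binom nr$. From now on we write $H_r$ for $H_r^F$. A point is \emph{umbilic} if all $\kappa_j$ are equal there. If every point is umbilic, with common value $\lambda>0$, then differentiating $\dd\bnu^F=\lambda\,\dd x$ shows that $\lambda$ is constant. Hence $\Sigma$ is a truncated Wulff shape.

Let $\mathcal G_r$ be the component of $\{\sigma_r>0\}\subset\R^n$ that contains the positive cone. We use the following standard facts \cite{Garding,MR}. The symmetric matrices with eigenvalues in $\mathcal G_r$ form an open convex cone, on which the derivative of $\sigma_r$ is positive definite. If $\kappa\in\mathcal G_r$ and $H_r=1$, the Newton-Maclaurin inequalities give
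\begin{equation}\label{eq:NM}
H_1\ge1,\qquad H_{r-1}\ge1,\qquad H_{r+1}\le1 .
\end{equation}
Here $H_1=1$ forces umbilicity if $r\ge2$, and $H_2=1$ forces it if $r=1$.

\subsection{Capillary hypersurfaces in a wedge}
Let $\Sigma$ be $\bom$-capillary and disjoint from $L$. The set $\overline\Omega\setminus\Sigma$ is open and closed in $\overline\W\setminus\Sigma$. So a connected subset of $\overline\W\setminus\Sigma$ that meets $\overline\Omega$ is contained in it. In particular $\overline\Omega\cap L=\varnothing$ and $\partial\Gamma_i=\partial_i\Sigma$. Along $\partial_i\Sigma$ we have
\begin{equation}\label{eq:angle}
\bnu=\cos\vartheta\,\nn_i+\sin\vartheta\,\mm_i
\end{equation}
for a function $\vartheta$ with values in $(0,\pi)$.

\begin{lemma}\label{lem:bdry}
Suppose that $\partial_i\Sigma\neq\varnothing$.
\begin{enumerate}
\item At a point of $\partial_i\Sigma$, the normal $\bnu$ is determined by $\mm_i$ and $\omega_i$.
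\item Along $\partial_i\Sigma$, the point $\bnu^F$ maximizes $\inner{\cdot,\mm_i}$ on $K_i$. Moreover $\mathcal L_i>0$.
\item At some point of $\partial_i\Sigma$, at least $n-1$ of the $\kappa_j$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the monotonicity used in \cite{JWXZ2,MMY}. For $\gamma(\vartheta)=\cos\vartheta\,\nn_i+\sin\vartheta\,\mm_i$, the derivative of $\inner{\Phi(\gamma),\nn_i}$ is $-\sin\vartheta\,\inner{A^F\gamma',\gamma'}<0$.

(2) For $b\in K_i$ we have $\sin\vartheta\,\inner{\bnu^F-b,\mm_i}=\inner{\bnu^F-b,\bnu}\ge0$, strictly if $b\in\mathring K$. As $\int_{\partial\Gamma_i}\mm_i\,\dd s=0$, this gives $\mathcal L_i>0$.

(3) Differentiating $\inner{\bnu^F,\nn_i}=\omega_i$ shows that $\dd\bnu^F$ preserves $T\partial_i\Sigma$. At a point of $\overline{\Gamma_i}$ farthest from the origin,
\[
\inner{\dd\bnu(X),X}=\sin\vartheta\,\inner{\dd\mm_i(X),X}>0\qquad\text{for }0\ne X\in T\partial_i\Sigma.
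\]
Hence the eigenvalues of $\dd\bnu^F$ on $T\partial_i\Sigma$ are positive there.
\end{proof}

\section{Minkowski type formulae}\label{sec:mink}

We compute the volume enclosed by the parallel hypersurfaces of \cite{JWXZ,MMY} in several ways. Put $\bar F=F(\bnu)-\inner{\kF,\bnu}$.

\begin{proof}[Proof of Theorem \ref{thm:mink}]
Let $\psi_t(x)=x+t(\bnu^F(x)-\kF)$. The velocity is tangent to $P_i$ along $\partial_i\Sigma$, and $\Sigma$ is transversal to the faces. So for small $|t|$ the hypersurface $\psi_t(\Sigma)$ is embedded, has its boundary on $P_1\cup P_2$, and encloses a domain $\Omega_t\subset\W$. Since $\dd\psi_t=\mathrm{Id}+t\,\dd\bnu^F$, its normal at $\psi_t(x)$ is $\bnu(x)$ and its area element is $\mathcal P(t)\dA$, where
\[
\mathcal P(t)=\prod_{j=1}^n(1+t\kappa_j)=\sum_{j=0}^n\binom njH_jt^j .
\]
The first variation of volume gives
\begin{equation}\label{eq:dvol}
\frac{\dd}{\dd t}|\Omega_t|=\int_\Sigma\bar F\,\mathcal P(t)\dA .
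\end{equation}
The vector field $y\mapsto\inner{y+t\kF,\ee}\ee$ has divergence $1$ and is tangent to both faces. Therefore
\begin{equation}\label{eq:vol}
|\Omega_t|=\int_\Sigma(p+tq)\,\mathcal P(t)\dA .
\end{equation}
Differentiate \eqref{eq:vol} and compare the coefficient of $t^{j-1}$ with that in \eqref{eq:dvol}:
\[
\binom n{j-1}\int_\Sigma\bar FH_{j-1}\dA
=j\binom nj\int_\Sigma pH_j\dA+j\binom n{j-1}\int_\Sigma qH_{j-1}\dA .
\]
Since $j\binom nj=(n+1-j)\binom n{j-1}$, this is \eqref{eq:mink}.
\end{proof}

The position vector is also tangent to the faces, so
\[
(n+1)|\Omega_t|=\int_\Sigma\bigl(\inner{x,\bnu}+t\bar F\bigr)\mathcal P(t)\dA .
\]
Comparison with \eqref{eq:dvol} recovers the formulae of \cite[Theorem 1.1]{MMY}:
\begin{equation}\label{eq:oldmink}
\int_\Sigma\bar FH_{j-1}\dA=\int_\Sigma H_j\inner{x,\bnu}\dA,\qquad j=1,\dots,n .
\end{equation}

\begin{proposition}\label{prop:identity}
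In the situation of Theorem \ref{thm:mink}, suppose that $H_r\equiv1$. Then
\begin{equation}\label{eq:identity}
\int_\Sigma\Bigl(\bigl[n(H_1-1)+(n-r)(1-H_{r+1})\bigr]p+r(H_{r-1}-1)\,q\Bigr)\dA=0 .
\end{equation}
\end{proposition}

\begin{proof}
Take $j=r$ in \eqref{eq:mink}. By \eqref{eq:oldmink} and \eqref{eq:vol}, the left side is $(n+1)|\Omega|=(n+1)\int_\Sigma p\dA$. Hence
\[
\int_\Sigma(H_{r-1}\,q-p)\dA=0 .
\]
Next, the left sides of \eqref{eq:mink} for $j=1$ and $j=r+1$ coincide. Subtracting the right sides gives
\[
\int_\Sigma\bigl(nH_1\,p-(n-r)H_{r+1}\,p-r\,q\bigr)\dA=0 .
\]
Add $r$ times the first identity to the second.
\end{proof}

For $r=1$, \eqref{eq:identity} reads $\int_\Sigma(1-H_2)\inner{x,\ee}\inner{\bnu,\ee}\dA=0$. For surfaces it is a directional relative of Blaschke's integral formula in the theory of infinitesimal bendings.

We also need balancing formulae, whose isotropic versions with $r=1$ are well known; see for instance \cite{JXZ,Park2}. If $\Gamma_{i,t}$ are the wetted regions of $\Omega_t$, the divergence theorem gives $\int_\Sigma\mathcal P(t)\,\bnu\dA=-\sum_i|\Gamma_{i,t}|\,\nn_i$. As $\nn_1,\nn_2$ are linearly independent, there are numbers $V_{i,j}$ such that
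\begin{equation}\label{eq:Vij}
|\Gamma_{i,t}|=\sum_{j=0}^n\binom njV_{i,j}t^j,\qquad
\int_\Sigma H_j\,\bnu\dA=-\sum_{i=1}^2V_{i,j}\,\nn_i .
\end{equation}
Clearly $V_{i,0}=|\Gamma_i|$, and the first variation of $|\Gamma_{i,t}|$ gives $nV_{i,1}=\mathcal L_i$. If $H_r$ is constant, then \eqref{eq:Vij} and \eqref{eq:oldmink} yield
\begin{align}
V_{i,r}&=H_r\,|\Gamma_i|,\label{eq:balance}\\
(n+1)H_r|\Omega|&=\int_\Sigma H_{r-1}F(\bnu)\dA+\sum_{i=1}^2\omega_iV_{i,r-1}.\label{eq:scaling}
\end{align}

\section{Heintze-Karcher type inequality}\label{sec:HK}

In this section $F>0$, and $\Sigma$ is $\bom$-capillary and disjoint from $L$. Let $F^o$ be the Minkowski functional of $K$, and put
\[
d(y)=\min_{x\in\Sigma}F^o(x-y),\qquad h_i(y)=-\inner{y,\nn_i}.
\]
A point $x$ attaining the minimum is called a \emph{foot point} of $y$. By the triangle inequality and the strict convexity of $K$, it is then the only foot point of each point of the open segment from $y$ to $x$. The next lemma is a form of the touching argument of \cite{JWXZ2,MMY}.

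\begin{lemma}\label{lem:foot}
Let $x$ be a foot point of $y\in\overline\Omega\setminus\Sigma$. If $x\in\mathring\Sigma$, then $y=x-d(y)\bnu^F(x)$ and $\kappa_j(x)\le1/d(y)$ for all $j$. If $x\in\partial_i\Sigma$, then $h_i(y)\le\omega_i\,d(y)$.
\end{lemma}

\begin{proof}
Write $b=(x-y)/d(y)=\Phi(\xi)$, so that $\inner{b,\xi}>0$. The segment from $y$ to $x$ lies in $\overline\Omega$, hence $\inner{b,\bnu(x)}\ge0$.

If $x\in\mathring\Sigma$, then $\xi=\pm\bnu$, and these two inequalities give $\xi=\bnu$. Thus $y+d(y)\mathcal W$ touches $\Sigma$ from inside at $x$, which gives the bound on $\kappa_j$.

If $x\in\partial_i\Sigma$, minimality gives $\xi=\lambda\bnu-\mu\nn_i$ with $\mu\ge0$. Since $\inner{b,\nn_i}=h_i(y)/d(y)\ge0$ and $\inner{b,\xi}>0$, we have $\lambda>0$. If $\mu=0$, then $b=\bnu^F$. If $\mu>0$, then by \eqref{eq:support}
\[
\mu\inner{\bnu^F-b,\nn_i}=\lambda\inner{\bnu^F-b,\bnu}+\inner{b-\bnu^F,\xi}\ge0 .
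\]
In both cases $\inner{b,\nn_i}\le\omega_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Let $\zeta(x,t)=x-t\bnu^F(x)$ and
\[
Z=\{(x,t)\in\mathring\Sigma\times[0,\infty)\mid\zeta(x,t)\in\overline\Omega,\ d(\zeta(x,t))=t\}.
\]
This set is relatively closed. Its fibre over $x$ is an interval $[0,c(x)]$ with $0<c(x)\le1/\max_j\kappa_j(x)$. Put
\[
J(x,t)=\prod_{j=1}^n(1-t\kappa_j),\qquad
\mathcal H(x,t)=\frac1n\sum_{j=1}^n\frac{\kappa_j}{1-t\kappa_j}.
\]
The Jacobian of $\zeta$ on $Z$ is $F(\bnu)J$. For $0\le t<c(x)$ we have $\partial_tJ=-n\mathcal HJ$ and $\partial_t\mathcal H\ge\mathcal H^2$, with equality only if $x$ is umbilic. Hence $\mathcal H\ge H_1>0$, the function $J$ decreases in $t$, and
\[
\partial_t(J/\mathcal H)\le-(n+1)J .
\]
This is the monotonicity used by Brendle \cite{Brendle}. Let $E(x)\ge0$ be the limit of $J/\mathcal H$ as $t\uparrow c(x)$. Integrating in $t$ and using the area formula, we get
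\begin{equation}\label{eq:basic}
(n+1)|\zeta(Z)|+\int_\Sigma F(\bnu)E\dA\le\int_\Sigma\frac{F(\bnu)}{H_1}\dA ,
\end{equation}
and equality forces every point to be umbilic.

\smallskip
\textbf{Case (a).} By Lemma \ref{lem:foot}, points of $\Omega$ have only interior foot points, so $\Omega\subset\zeta(Z)$. The Borel sets
\[
A_i=\{x\in\mathring\Sigma\mid\zeta(x,c(x))\in\Gamma_i\},\qquad i=1,2,
\]
are disjoint. Thus \eqref{eq:HK} follows from \eqref{eq:basic} once we show that
\begin{equation}\label{eq:wall}
\int_{A_i}F(\bnu)E\dA\ge n|\omega_i|\frac{|\Gamma_i|^2}{\mathcal L_i}
\qquad\text{if }\omega_i<0\text{ and }\Gamma_i\ne\varnothing .
\end{equation}

Fix such an $i$, and write $A=A_i$, $h=h_i$ and $\beta=-\inner{\bnu^F,\nn_i}$. Then $h(\zeta(x,t))=h(x)-t\beta(x)$, so $\beta>0$ and $c=h/\beta$ on $A$. For $\varepsilon\ge0$, the map
\[
\pi_\varepsilon(x)=\zeta\Bigl(x,\frac{h(x)-\varepsilon}{\beta(x)}\Bigr)
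\]
is smooth on $\{\beta>0\}$ and takes values in the hyperplane $\{h=\varepsilon\}$. At a point $x\in A$ with $h(x)>\varepsilon$, its Jacobian is $F(\bnu)J(x,c-\varepsilon/\beta)/\beta$.

Let $y\in\Gamma_i$. By Lemma \ref{lem:foot} it has an interior foot point $x$. The normal ray from $x$ leaves $\overline\W$ at $y$, so $x\in A$ and $y=\pi_0(x)$. Hence
\begin{equation}\label{eq:onto}
|\Gamma_i|\le\int_A\frac{F(\bnu)}{\beta}J(x,c)\dA .
\end{equation}
For $\varepsilon>0$, the map $\pi_\varepsilon$ sends $A\cap\{h>\varepsilon\}$ into $\Omega$. It is injective on this set, because $x$ is the only foot point of $\pi_\varepsilon(x)$. For small $\varepsilon$ we obtain
\begin{equation}\label{eq:into}
\begin{aligned}
\int_{A\cap\{h>\varepsilon\}}\frac{F(\bnu)}{\beta}J\Bigl(x,c-\frac\varepsilon\beta\Bigr)\dA
&\le|\Omega\cap\{h=\varepsilon\}|\\
&=|\Gamma_i|+\int_{\Sigma\cap\{h\le\varepsilon\}}\inner{\bnu,\nn_i}\dA ,
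\end{aligned}
\end{equation}
where the last step is the divergence theorem on $\Omega\cap\{h<\varepsilon\}$. Since $\beta=|\omega_i|$ on $\partial_i\Sigma$, we have $\beta>0$ on the strip $\Sigma\cap\{h\le\varepsilon\}$. Combining \eqref{eq:onto} and \eqref{eq:into} with $J\le1$ gives
\begin{multline*}
\int_{A\cap\{h>\varepsilon\}}\frac{F(\bnu)}{\beta}\Bigl[J\Bigl(x,c-\frac\varepsilon\beta\Bigr)-J(x,c)\Bigr]\dA\\
\le\int_{\Sigma\cap\{h\le\varepsilon\}}\Bigl(\inner{\bnu,\nn_i}+\frac{F(\bnu)}{\beta}\Bigr)\dA .
\end{multline*}
On $\partial_i\Sigma$, \eqref{eq:angle} gives $F(\bnu)=\omega_i\cos\vartheta+\inner{\bnu^F,\mm_i}\sin\vartheta$. So the integrand on the right equals $\inner{\bnu^F,\mm_i}\sin\vartheta/|\omega_i|$ there, while $|\nabla^\Sigma h|=\sin\vartheta$. Divide by $\varepsilon$ and let $\varepsilon\to0$. By the coarea formula the right side tends to $\mathcal L_i/|\omega_i|$. The integrand on the left is nonnegative, so Fatou's lemma gives
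\[
n\int_{A'}\frac{F(\bnu)}{\beta^2}\,(\mathcal HJ)(x,c)\dA\le\frac{\mathcal L_i}{|\omega_i|},
\qquad A'=\{x\in A\mid J(x,c)>0\}.
\]
By \eqref{eq:onto} and the Cauchy-Schwarz inequality,
\[
|\Gamma_i|^2\le\Bigl(\int_{A'}\frac{F(\bnu)}{\beta}J(x,c)\dA\Bigr)^2
\le\frac{\mathcal L_i}{n|\omega_i|}\int_{A'}F(\bnu)E\dA .
\]
This proves \eqref{eq:wall}.

\smallskip
\textbf{Case (b).} Here $0\in K_1$. By Lemma \ref{lem:bridge}, $\omega_2>0$ and $\inner{b,\nn_1}<0$ on $K_2$. Let $y\in\Omega\setminus\zeta(Z)$. By Lemma \ref{lem:foot}, its foot points lie on $\partial_2\Sigma$, and $t:=h_2(y)/\omega_2\le d(y)$. The convex set $(y+t\mathring K)\cap\overline\W$ contains $y$ and misses $\Sigma$, so it lies in $\overline\Omega$. Also $y+tK_2\subset P_2$. It follows that $y+tK_2\subset\overline{\Gamma_2}$. By Fubini's theorem,
\[
|\Omega\setminus\zeta(Z)|\le\omega_2\int_0^\infty G(t)\,\dd t,\qquad
G(t)=\bigl|\{z\in\nn_2^\perp\mid z+t(K_2-\kF)\subset\overline{\Gamma_2}\}\bigr| .
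\]
Since $\Gamma_2$ is convex, the Brunn-Minkowski inequality shows that $G^{1/n}$ is concave on its support. For small $t>0$, Lemma \ref{lem:bdry}(2) shows that the inner parallel set defining $G(t)$ is the closure of $\Gamma_{2,-t}$. Hence $G(0)=|\Gamma_2|$ and $G'(0)=-\mathcal L_2$, and therefore
\[
\int_0^\infty G(t)\,\dd t\le|\Gamma_2|\int_0^\infty\Bigl(1-\frac{t\mathcal L_2}{n|\Gamma_2|}\Bigr)_+^n\dd t=\frac n{n+1}\,\frac{|\Gamma_2|^2}{\mathcal L_2}.
\]
Together with \eqref{eq:basic}, this gives \eqref{eq:HK}.

\smallskip
In both cases, equality in \eqref{eq:HK} implies equality in \eqref{eq:basic}, so $\Sigma$ is a truncated Wulff shape. Conversely, equality holds whenever $H_1$ is constant, by \eqref{eq:balance} and \eqref{eq:scaling} with $r=1$.
\end{proof}

\section{Alexandrov type theorem}\label{sec:alex}

We quote two known results. An $\bom$-capillary hypersurface $\Sigma$ with constant $H_r$ is a truncated Wulff shape in each of the following situations.
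\begin{enumerate}
\item[(A)] $\partial\Sigma$ is empty \cite{HLMG} or lies in a single face \cite{JWXZ2}.
\item[(B)] $\kF$ can be chosen in $\mathring K$, or $r=1$ and $\kF$ can be chosen in $K$ \cite[Theorem 1.6]{MMY}.
\end{enumerate}

\begin{lemma}\label{lem:reduce}
An $\bom$-capillary hypersurface with constant $H_r$ that is not a spanner is a truncated Wulff shape.
\end{lemma}

\begin{proof}
If $\Sigma\cap L=\varnothing$, apply (A). If $x\in\Sigma\cap L$, every point of $\bnu^F(x)+L$ is a possible choice of $\kF$. By transversality this affine space is not tangent to $\mathcal W$, so it meets $\mathring K$. Apply (B).
\end{proof}

\begin{lemma}\label{lem:positive}
Let $\Sigma$ be an $\bom$-capillary spanner with constant $H_r$.
\begin{enumerate}
\item If $H_r>0$, then $\kappa\in\mathcal G_r$ everywhere.
\item We have $H_r>0$ if $r=1$, or if some $b\in K$ satisfies $\inner{b,\nn_i}<\omega_i$ for $i=1,2$. Such a point $b$ exists in the bridge range.
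\end{enumerate}
\end{lemma}

\begin{proof}
(1) At the point given by Lemma \ref{lem:bdry}(3), say $\kappa_1,\dots,\kappa_{n-1}>0$. Then $\sigma_r$ is increasing in $\kappa_n$. So $\kappa$ can be joined to the positive cone within $\{\sigma_r>0\}$, that is, $\kappa\in\mathcal G_r$. As $\Sigma$ is connected, this holds everywhere.

(2) For $r=1$, \eqref{eq:balance} reads $nH_1|\Gamma_i|=\mathcal L_i>0$. Now let $b$ be as stated. Moving $b$ parallel to $L$ until it reaches $\mathcal W$, we see that the open set
\[
\{\xi\in\mathbb S^n\mid\inner{\Phi(\xi),\nn_i}<\omega_i,\ i=1,2\}
\]
is nonempty. By Sard's theorem it contains a regular value $\xi$ of $\bnu$. Since $\overline\Omega$ lies in the convex hull of $\Sigma$, the maximum of $\inner{\cdot,\xi}$ on $\overline\Omega$ is attained at some $x\in\Sigma$. If $x\in\partial_i\Sigma$, then $\xi=\lambda\bnu+\mu\nn_i$ with $\lambda,\mu\ge0$. Either $\xi=\bnu$, or $\mu>0$ and \eqref{eq:support} gives $\inner{\Phi(\xi)-\bnu^F,\nn_i}\ge0$. Both contradict the choice of $\xi$. So $x$ is an interior point with $\bnu(x)=\xi$, and $\dd\bnu$ is positive definite there. Hence $H_r>0$.

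In the bridge range, take for $b$ the midpoint of a point of $K_1$ and a point of $K_2$.
\end{proof}

For surfaces of constant mean curvature, the next proposition is noted in \cite{McCuan}, and the treatment of boundary contact goes back to \cite{Wente}. We give the proof, since our equation is anisotropic and fully nonlinear. It uses the following case of Serrin's corner lemma.

\begin{lemma}[{\cite[Lemma 2]{Serrin}}]\label{lem:serrin}
Let $\ee\perp\nn$ be unit vectors, and let $Q$ be the part of a closed ball about $0$ where $\inner{\cdot,\ee}\le0$ and $\inner{\cdot,\nn}\le0$. Let $w\in C^2(Q)$ be a nonnegative solution of a uniformly elliptic equation $a^{jk}w_{jk}+b^jw_j=0$ with coefficients smooth on $Q$. Suppose that $\ee$ is an eigenvector of $(a^{jk})$ along $Q\cap\ee^\perp$. If $w$, $Dw$ and $D^2w$ vanish at $0$, then $w\equiv0$.
\end{lemma}

\begin{proposition}\label{prop:sym}
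Let $\ee\in L$ be a unit vector, let $R$ be the reflection in $\ee^\perp$, and suppose that $RK=K$. Let $\Sigma$ be an $\bom$-capillary spanner with constant $H_r>0$. After a translation of $\Sigma$ along $\ee$, we have $R\Sigma=\Sigma$, and $p>0$ on a dense subset of $\Sigma$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The critical position.} Put $s=\inner{\cdot,\ee}$ and call $\ee$ vertical. The vertical line through a point of $\Sigma$ lies entirely in $\W$ or entirely in one face. If $\inner{\bnu,\ee}\ne0$ at that point, the line passes there between $\overline\Omega$ and its complement. Let $\mathcal C\subset\Sigma\times\Sigma$ consist of the pairs of distinct points on a common vertical line, together with the pairs $(x,x)$ for which $\inner{\bnu(x),\ee}=0$. This set is nonempty and compact. Translate $\Sigma$ so that
\[
\max_{(x,z)\in\mathcal C}\bigl(s(x)+s(z)\bigr)=0 .
\]
If $\inner{\bnu(x),\ee}<0$, there is another point of $\Sigma$ vertically above $x$. It follows that
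\begin{equation}\label{eq:graph}
\inner{\bnu,\ee}\ge0\ \text{ on }\Sigma\cap\{s=0\},\qquad
\inner{\bnu,\ee}>0\ \text{ on }\Sigma\cap\{s>0\}.
\end{equation}
For $x\in\Sigma$ with $s(x)>0$, the open segment from $x$ to $Rx$ misses $\Sigma$, and so lies in $\overline\Omega$. Applying this to the highest point of $\overline\Omega$ on each vertical line gives
\begin{equation}\label{eq:incl}
R\overline\Omega\cap\{s\le0\}\subset\overline\Omega .
\end{equation}

The set $\Sigma^*=\{z\in\Sigma\mid(z,Rz)\in\mathcal C\}$ is nonempty, closed and $R$-invariant. We claim that $\Sigma$ and $R\Sigma$ coincide near each $z\in\Sigma^*$. Granting this, all points of $\Sigma\setminus\{s=0\}$ near $z$ belong to $\Sigma^*$. They are dense near $z$, because $\ee$ is tangent to $\Sigma$ at $z$ if $s(z)=0$. So $\Sigma^*$ is open, and $\Sigma^*=\Sigma$. The proposition then follows from \eqref{eq:graph}. It remains to prove the claim, and we may assume $s(z)\le0$.

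\smallskip
\textbf{Step 2. The linearized equation.} The hypersurface $R\Sigma$ is $\bom$-capillary and has the same constant $H_r$. It also has the same outward normal as $\Sigma$ at $z$. If $s(z)=0$, this holds because $\bnu(z)\perp\ee$. If $s(z)<0$ and $z$ is an interior point, it follows from \eqref{eq:incl}. If $s(z)<0$ and $z\in\partial_i\Sigma$, then \eqref{eq:incl} shows that the two wetted regions have the same conormal at $z$, and Lemma \ref{lem:bdry}(1) applies.

If $z$ is an interior point, let $\vv=\bnu(z)$ and let $B$ be a small closed ball about $0$ in $\vv^\perp$. If $z\in\partial_i\Sigma$, let $\vv=\mm_i(z)$ and let $B$ be the half of such a ball where $\inner{\cdot,\nn_i}\le0$. Near $z$, write $\Sigma$ as the graph $\{z+\xi-u(\xi)\vv\mid\xi\in B\}$, and $R\Sigma$ likewise with a function $\tilde u$. The normal of $\Sigma$ is a positive multiple of $\vv+Du$. Put $f(\eta)=F(\vv+\eta)$ for $\eta\in\vv^\perp$. Then $D^2f>0$, and the projection of $\bnu^F$ to $\vv^\perp$ is $Df(Du)$. So the $\kappa_j$ are the eigenvalues of $D^2f(Du)D^2u$, and both $u$ and $\tilde u$ solve
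\[
\mathcal Q(Du,D^2u):=\sigma_r\bigl(D^2f(Du)\,D^2u\bigr)=\binom nrH_r .
\]

Let $u_\tau=(1-\tau)u+\tau\tilde u$ for $\tau\in[0,1]$. We have $Du(0)=D\tilde u(0)$. By Lemma \ref{lem:positive}(1) and the convexity of G\aa rding's cone of matrices, the eigenvalues of $D^2f(Du_\tau)D^2u_\tau$ lie in $\mathcal G_r$ at $0$. After shrinking $B$, this holds on $B$ for all $\tau$. Hence $w=\tilde u-u$ solves a uniformly elliptic equation with smooth coefficients,
\[
a^{jk}w_{jk}+b^jw_j=0,\qquad
a^{jk}=\int_0^1\frac{\partial\mathcal Q}{\partial u_{jk}}(Du_\tau,D^2u_\tau)\,\dd\tau,
\]
and $w(0)=0$, $Dw(0)=0$.

\smallskip
\textbf{Step 3. The maximum principle.} We show that $w\equiv0$.

\textbf{Case 1.} $s(z)<0$. By \eqref{eq:incl}, $w\ge0$ on $B$. The strong maximum principle, or Hopf's lemma if $z\in\partial\Sigma$, gives $w\equiv0$.

\textbf{Case 2.} $s(z)=0$ and $z\in\mathring\Sigma$. Now $\vv\perp\ee$ and $\tilde u=u\circ R$. So $w$ is odd in $s$, and $w\ge0$ on $B\cap\{s\le0\}$. Hopf's lemma gives $w\equiv0$.

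\textbf{Case 3.} $s(z)=0$ and $z\in\partial_i\Sigma$. By \eqref{eq:angle} we again have $\vv\perp\ee$. As before, $w$ is odd in $s$ and nonnegative on $Q=B\cap\{s\le0\}$. Since $f\circ R=f$ and $u_\tau\circ R=u_{1-\tau}$, the matrix $a=(a^{jk})$ satisfies $a(R\xi)=Ra(\xi)R$. So $\ee$ is an eigenvector of $a$ along $\ee^\perp$. To apply Lemma \ref{lem:serrin} we need $D^2w(0)=0$. As $w=u\circ R-u$, this amounts to
\begin{equation}\label{eq:mixed}
D^2u(0)(\ee,X)=0\qquad\text{for all }X\in\vv^\perp\cap\ee^\perp .
\end{equation}
By \eqref{eq:graph}, $\partial_{\ee}u$ is nonnegative on $B\cap\ee^\perp$, and it vanishes at $0$. This gives \eqref{eq:mixed} for $X\perp\nn_i$. On the flat part of $\partial B$, the capillary condition reads $\inner{Df(Du),\nn_i}=\omega_i$. Differentiating it along $\ee$ gives
\[
D^2u(0)(\ee,N)=0,\qquad N=D^2f(Du(0))\,\nn_i .
\]
Here $\inner{N,\nn_i}>0$. Also $N\perp\ee$, because $R$ fixes $Du(0)$ and hence commutes with $D^2f(Du(0))$. This proves \eqref{eq:mixed}, and so $w\equiv0$.
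\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduce} we may assume that $\Sigma$ is a spanner. After a dilation, $H_r\equiv1$. Translating $K$ along $\ee$ does not change $\bom$, so we may assume $RK=K$. Then $R\bnu^F\in K$, and \eqref{eq:support} gives
\[
2q=\inner{\bnu^F-R\bnu^F,\bnu}\ge0 .
\]
By Proposition \ref{prop:sym}, after a translation of $\Sigma$ we have $p>0$ on a dense set, and hence $p\ge0$ everywhere. By Lemma \ref{lem:positive}(1) and \eqref{eq:NM}, the three functions
\[
(H_1-1)\,p,\qquad(n-r)(1-H_{r+1})\,p,\qquad(H_{r-1}-1)\,q
\]
are nonnegative. By \eqref{eq:identity} they vanish identically. If $r\ge2$ we obtain $H_1\equiv1$, and if $r=1$ we obtain $H_2\equiv1$. In either case every point is umbilic, so $\Sigma$ is a truncated Wulff shape.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Again we may assume that $\Sigma$ is a spanner. By Lemma \ref{lem:positive}, the constant curvature is positive, and we normalize it to be $1$.

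(i) Suppose first that $K^+$ meets $\mathring K$. Translate $K$ so that $0\in K^+\cap\mathring K$. Then $F>0$ and $\omega_1,\omega_2\le0$. By \eqref{eq:balance} and \eqref{eq:scaling}, equality holds in \eqref{eq:HK}, and Theorem \ref{thm:HK}(a) applies.

Otherwise, take $b\in K^+$. If $\inner{b,\nn_1}>\omega_1$, move $b$ slightly towards an interior point of $K$ at which $\inner{\cdot,\nn_2}>\omega_2$. This produces a point of $K^+\cap\mathring K$, a contradiction. So $\inner{b,\nn_1}=\omega_1$, and likewise $\inner{b,\nn_2}=\omega_2$. Now (B) applies with $\kF=b$.

(ii) Say $\Gamma_2$ is convex. Translate $K$ so that $0\in K_1\cap\mathring K$. Then $F>0$, $\omega_1=0$ and $\omega_2>0$. By Lemma \ref{lem:bdry}(2), $\overline{\Gamma_{2,t}}=\overline{\Gamma_2}+t(K_2-\kF)$ for small $t\ge0$. So the numbers $V_j=V_{2,j}$ in \eqref{eq:Vij} are the mixed volumes of $\overline{\Gamma_2}$ and $K_2$. They are positive, and $V_j^2\ge V_{j-1}V_{j+1}$ by the Alexandrov-Fenchel inequality \cite{Schneider}. Since $V_r=V_0$ by \eqref{eq:balance}, we get $V_j\ge V_0$ for $0\le j\le r$. In particular
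\[
V_{r-1}\ge\frac{V_0^2}{V_1}=n\frac{|\Gamma_2|^2}{\mathcal L_2}.
\]
Now \eqref{eq:scaling} and \eqref{eq:NM} give
\[
(n+1)|\Omega|=\int_\Sigma H_{r-1}F(\bnu)\dA+\omega_2V_{r-1}
\ge\int_\Sigma\frac{F(\bnu)}{H_1}\dA+n\omega_2\frac{|\Gamma_2|^2}{\mathcal L_2}.
\]
Thus equality holds in Theorem \ref{thm:HK}(b), and $\Sigma$ is a truncated Wulff shape.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from Theorem \ref{thm:general}(i) and Lemma \ref{lem:bridge}. The first assertion of (ii) is Theorem \ref{thm:main} with $r=1$, combined with Lemmas \ref{lem:reduce} and \ref{lem:positive}(2).

For the second assertion, note that when $F\equiv1$, the set $K^+$ is empty exactly when the closed spherical caps with centres $\nn_i$ and radii $\pi-\theta_i$ are disjoint. The angle between $\nn_1$ and $\nn_2$ is $\pi-\alpha$. So the condition is $(\pi-\theta_1)+(\pi-\theta_2)<\pi-\alpha$, that is, $\theta_1+\theta_2>\pi+\alpha$.
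\end{proof}

\begin{thebibliography}{99}

\bibitem{Alex} A. D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. (4) \textbf{58} (1962), 303--315.

\bibitem{Brendle} S. Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 247--269.

\bibitem{Finn} R. Finn, \emph{Equilibrium capillary surfaces}, Springer, New York, 1986.

\bibitem{Garding} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{HLMG} Y. He, H. Li, H. Ma and J. Ge, \emph{Compact embedded hypersurfaces with constant higher order anisotropic mean curvatures}, Indiana Univ. Math. J. \textbf{58} (2009), 853--868.

\bibitem{JWXZ} X. Jia, G. Wang, C. Xia and X. Zhang, \emph{Heintze-Karcher inequality and capillary hypersurfaces in a wedge}, arXiv:2209.13839.

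\bibitem{JWXZ2} X. Jia, G. Wang, C. Xia and X. Zhang, \emph{Alexandrov's theorem for anisotropic capillary hypersurfaces in the half-space}, Arch. Ration. Mech. Anal. \textbf{247} (2023); arXiv:2211.02913.

\bibitem{JXZ} X. Jia, C. Xia and X. Zhang, \emph{A Heintze-Karcher-type inequality for hypersurfaces with capillary boundary}, J. Geom. Anal. \textbf{33} (2023); arXiv:2203.06931.

\bibitem{MMY} H. Ma, J. Ma and M. Yang, \emph{Anisotropic capillary hypersurfaces in a wedge}, arXiv:2403.19815.

\bibitem{McCuan} J. McCuan, \emph{Symmetry via spherical reflection and spanning drops in a wedge}, Pacific J. Math. \textbf{180} (1997), 291--323; arXiv:math/9509220.

\bibitem{MR} S. Montiel and A. Ros, \emph{Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures}, in: Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. \textbf{52}, Longman, 1991, 279--296.

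\bibitem{Park} S.-H. Park, \emph{Every ring type spanner in a wedge is spherical}, Math. Ann. \textbf{332} (2005), 475--482.

\bibitem{Park2} S.-H. Park, \emph{On a necessary condition for spanners in a wedge}, Pacific J. Math. \textbf{234} (2008), 161--165.

\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Serrin} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Ration. Mech. Anal. \textbf{43} (1971), 304--318.

\bibitem{Wente} H. C. Wente, \emph{The symmetry of sessile and pendent drops}, Pacific J. Math. \textbf{88} (1980), 387--397.

\bibitem{Wente2} H. C. Wente, \emph{Tubular capillary surfaces in a convex body}, in: Advances in geometric analysis and continuum mechanics, International Press, 1995, 288--298.

\end{thebibliography}

\end{document}
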